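\documentclass[11pt,twoside,a4paper]{article}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\pa}{\partial}
\newcommand{\opa}{\overline\pa}
\newcommand{\ol}{\overline}
\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\D{\mathbb{D}}
\newcommand\PP{\mathbb{P}}
\newcommand\F{\mathcal{F}}
\newcommand\Sing{\mathrm{Sing}(\mathcal{F})}
\newcommand\BB{\mathrm{BB}}
\newcommand\tr{\mathrm{tr}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

{\LARGE \centerline{A Poincar\'e--Bendixson theorem for generic}
\vspace{0.2cm}
\centerline{holomorphic foliations of the projective plane}}
\vspace{0.8cm}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We describe the closures of the leaves of a generic holomorphic foliation of degree $d\geq 2$ on $\C\PP^2$. Every leaf accumulates at every singular point, and off the closure of a separatrix the foliation is transversely hyperbolic and complete. The proof rests on an index theorem for invariant sets passing through hyperbolic singularities: the sum of the Baum--Bott indices of the singular points missed by such a set is real and nonpositive.
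\end{abstract}

\vspace{0.5cm}

\section{Introduction}

Let $\F$ be a holomorphic foliation of $\C\PP^2$. Its leaves are Riemann surfaces immersed in $\C\PP^2\setminus\Sing$, and as a rule none of them is algebraic. What does the closure of a leaf look like?\\

Camacho, Lins Neto and Sad \cite{CLS} began the search for a complex Poincar\'e--Bendixson theorem by asking whether this closure must contain a singular point. This is the exceptional minimal set problem, whose higher dimensional versions are studied in \cite{LN}, \cite{Br2}, \cite{AB} and \cite{B}. An answer to it does not tell us which singular points a leaf reaches, nor what else lies in its closure. In this paper we treat these two questions for generic foliations.\\

A singular point $p$ is {\it hyperbolic} if the eigenvalues of the linear part of a vector field defining $\F$ at $p$ are nonzero and have a nonreal ratio $\lambda$. Its Baum--Bott index is then
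$$\BB(p)=2+\lambda+\lambda^{-1}.$$
We say that $\F$ is {\it transversely hyperbolic and complete} on a domain $\Omega$ without singular points if there is a holomorphic submersion $F:\tilde\Omega\to\D$ from the universal cover to the unit disc with the following properties: $F$ is equivariant under a homomorphism $\pi_1(\Omega)\to\mathrm{Aut}(\D)$, it is a trivial smooth fibration, and its fibers are the leaves of the lifted foliation.\\

We shall prove

\begin{thm} \label{main} \ \\
Let $\F$ be a holomorphic foliation of $\C\PP^2$ whose singular points are hyperbolic and which has no invariant algebraic curve. Assume that
\begin{equation} \label{star}
\sum_{p\in I}\BB(p)\notin(-\infty,0)\quad\text{for every subset } I\subset\Sing .
\end{equation}
Then all separatrices have the same closure $J$, and the following holds.
\begin{enumerate}
\item[(i)] The closure of every leaf contains $J$, and $J$ contains $\Sing$. Thus every leaf accumulates at every singular point.
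\item[(ii)] Either $J=\C\PP^2$, so that all leaves are dense, or $J$ is nowhere dense and $\F$ is transversely hyperbolic and complete on each component of $\C\PP^2\setminus J$. In particular, every leaf with a contracting holonomy germ lies in $J$.
\item[(iii)] A leaf in $J$ has closure $J$. A leaf $L$ in a component $\Omega$ of $\C\PP^2\setminus J$ has closure $J\cup Y$, where $Y$ is either $L$, or a closed real-analytic Levi-flat hypersurface of $\Omega$, or $\Omega$.
\end{enumerate}
\end{thm}

Condition (\ref{star}) only involves the eigenvalues at the singular points, and it is almost always satisfied:

\begin{cor} \label{generic} \ \\
For every $d\geq 2$, the conclusions of Theorem \ref{main} hold on an open dense subset of full measure of the space of foliations of degree $d$. They also hold in a neighborhood of the Jouanolou foliation of degree $d$.
\end{cor}

Both alternatives in (ii) occur on open sets of foliations. Loray and Rebelo \cite{LR} found open sets in which all leaves are dense. Alvarez and Deroin \cite{AD} showed that near the Jouanolou foliation of degree $2$ there is an invariant domain which is a disc bundle over a compact curve.\\

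For foliations with hyperbolic singularities and no invariant algebraic curve, the uniqueness of the minimal set follows from the work of Forn\ae ss and Sibony \cite{FS}, and the convexity of its complement is studied in \cite{DDK}. Corr\^ea and Reis \cite{CR} recently obtained lower bounds for the number of singular points in a leaf closure, for families related to Jouanolou's examples and their pull-backs. Fatou--Julia decompositions of foliations were introduced in \cite{GGS} and \cite{As}. In that language, (ii) says that the whole complement of the minimal set has Fatou behavior.\\

Theorem \ref{main} is deduced from an index theorem on compact K\"ahler surfaces. Call a set $M$ {\it transversely perfect} if it is the closure of a nonempty union of leaves and its trace on the transversal of any foliated chart has no isolated point.

\begin{thm} \label{index} \ \\
Let $\F$ be a holomorphic foliation with isolated singularities on a compact connected K\"ahler surface $X$. Let $M\subset X$ be transversely perfect, and assume that the singular points lying on $M$ are hyperbolic. Then, for every component $\Omega$ of $X\setminus M$,
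$$\sum_{p\in\Omega\cap\Sing}\BB(p)\ \in\ (-\infty,0].$$
The sum is strictly negative if $\Omega$ contains a hyperbolic singular point. If $\Omega$ contains no singular point, then $\F$ is transversely hyperbolic and complete on $\Omega$.
\end{thm}

No regularity of $M$ is required, and the singular points in $\Omega$ are arbitrary. In the extreme case $M\cap\Sing=\emptyset$, the theorem reads $c_1(N_\F)^2\leq 0$, which is impossible on $\C\PP^2$. For Theorem \ref{main} we need sets $M$ that do pass through singular points, the fact that the sum is {\it real}, and the case of equality.\\

Some ingredients of the proof have well-known models. The identity behind Theorem \ref{index} is the Chern--Weil formula of Hitchin \cite{H} and Simpson \cite{S} for the Higgs bundle $N_\F^{1/2}\oplus N_\F^{-1/2}$, written in scalar form. The case of equality resembles Touzet's theorem \cite{T} on foliations with pseudoeffective conormal bundle. Local transverse data are glued near an invariant set in \cite{Br2} and \cite[Section 3]{B}, and the complete metric we use at the singular points is of the type recalled in \cite[Section 6]{B}.\\

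The paper is arranged as follows. Section 2 collects identities for transverse metrics. In section 3 we glue the Poincar\'e metrics of the local transversals of $X\setminus M$ and show that the gluing errors are square integrable. In section 4 we equip $\Omega$ with a complete K\"ahler metric of infinite volume. Section 5 expresses the sum of the indices as a real integral over $\Omega$. In section 6 we correct the transverse metric by solving a Liouville type equation, after which the integrand has a sign. Theorem \ref{index} is proved in section 7, and Theorem \ref{main} and its corollary in section 8.\\

{\it Remark:} We do not know whether (\ref{star}) can be omitted, nor whether the last two possibilities for $Y$ in (iii) occur for a generic foliation.

\section{Preliminaries}

Let $(X,\omega_o)$ be a compact connected K\"ahler surface, and let $\F$ be defined locally by holomorphic $1$-forms $\varpi$ with isolated zeros. The Baum--Bott index of a singular point $p$ is
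\begin{equation} \label{bb}
\BB(p)=-\frac{1}{4\pi^2}\int_{\pa B}\beta\wedge d\beta ,
\end{equation}
where $B$ is a small ball around $p$ and $\beta$ is any smooth $(1,0)$-form near $\pa B$ with $d\varpi=\beta\wedge\varpi$. The sum of all indices is $c_1(N_\F)^2$, which equals $(d+2)^2$ for a foliation of degree $d$ on $\C\PP^2$ (see \cite[Chapter 3]{Br1}).\\

A {\it transverse metric} on an open set $W\subset X$ is a $(1,1)$-form given locally by
$$\eta=e^{\psi}\, i\varpi\wedge\ol\varpi$$
with $\psi$ smooth and real. This is the same as a Hermitian metric on $N_\F$ over $W$. The following forms do not depend on the choice of $\varpi$ and are smooth on all of $W$:
$$\theta=i\pa\opa\psi,\qquad \xi=\theta-\eta,\qquad e(\eta)=e^\psi\sigma\wedge\ol\sigma\geq 0,\quad\text{where }\sigma=\pa\psi\wedge\varpi+d\varpi .$$
On $W\setminus\Sing$ there is a unique $(1,0)$-form $\tau$ which vanishes on the $\omega_o$-orthogonal complement of $T\F$ and satisfies $\sigma=\tau\wedge\varpi$, or equivalently $\pa\eta=\tau\wedge\eta$. We have $e(\eta)=i\tau\wedge\ol\tau\wedge\eta$. Finally we put
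$$\mathcal{Q}(\eta)=\xi\wedge\xi-2e(\eta),\qquad \Phi=\tau\wedge d\tau-2i\,\tau\wedge\xi .$$

\begin{lem} \label{identities} \ \\
We have $\mathcal{Q}(\eta)=\theta\wedge\theta+2i\,d(\pa\eta)$ on $W$, and $\mathcal{Q}(\eta)=d\Phi$ on $W\setminus\Sing$. If $p\in W$ is a singular point and $B_r$ is the ball of radius $r$ around $p$, then
$$\lim_{r\to 0}\int_{\pa B_r}\Phi=-4\pi^2\,\BB(p).$$
\end{lem}

{\it Proof.} In a foliated chart $(z,t)$ with $\varpi=dt$ we have
$$i\pa\opa\eta=(\psi_{z\ol z}+|\psi_z|^2)\,i\,dz\wedge d\ol z\wedge\eta=\theta\wedge\eta+e(\eta).$$
Since $\eta\wedge\eta=0$, it follows that $\mathcal{Q}(\eta)=\theta\wedge\theta-2i\pa\opa\eta$. This is the first identity off $\Sing$, hence on $W$ by continuity.\\

The local form $\beta=\tau-\pa\psi$ satisfies $d\varpi=\beta\wedge\varpi$. Differentiating gives $d\beta\wedge\varpi=0$, and so $d\beta\wedge d\beta=0$. As $d\beta=d\tau-i\theta$, this means
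$$\theta\wedge\theta=d(\tau\wedge d\tau-2i\,\tau\wedge\theta).$$
Adding $2i\,d(\pa\eta)=2i\,d(\tau\wedge\eta)$ gives the second identity.\\

Near $p$ we substitute $\tau=\beta+\pa\psi$ and find
$$\Phi=\beta\wedge d\beta-d(\pa\psi\wedge\beta)-i\,\pa\psi\wedge\theta+2i\,\pa\eta .$$
The last two terms are smooth at $p$, so the limit follows from (\ref{bb}).\hfill$\square$\\

The {\it Poincar\'e form} of a Riemann surface with hyperbolic components is the area form of its complete conformal metric of curvature $-1$. Written as $e^\psi i\,dt\wedge d\ol t$, it satisfies $\psi_{t\ol t}=e^\psi$. Its pull-back by a local first integral of $\F$ without critical points is therefore a transverse metric with
\begin{equation} \label{model}
\xi=0,\qquad\tau=0.
\end{equation}

Next we recall the local picture at a hyperbolic singular point $p$. By Poincar\'e's linearization theorem there is a bidisc $U_p=\lbrace |x|<1,\ |y|<1\rbrace$ centered at $p$ on which $\varpi=x\,dy-\lambda y\,dx$. The separatrices are the two punctured axes. Off the axes we have the first integral
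$$t_p=\log y-\lambda\log x\ \in\ E_p=\C/2\pi i(\Z+\lambda\Z).$$
The fiber of $t_p$ over the class of $c\in\C$ is the image of the sector
$$\lbrace \zeta\in\C\mid \mathrm{Re}\,\zeta<0,\ \mathrm{Re}(c+\lambda\zeta)<0\rbrace$$
under $\zeta\mapsto(e^\zeta,e^{c+\lambda\zeta})$. It is therefore connected, and it accumulates on both separatrices.\\

Suppose that $M$ is transversely perfect and $p\in M$. Then $M\cap U_p$ is not contained in the axes. Hence
\begin{equation} \label{local}
M\cap U_p=\lbrace xy=0\rbrace\cup t_p^{-1}(K_p)
\end{equation}
for a {\it nonempty} closed set $K_p\subset E_p$.\\

Lastly, a complete Riemannian manifold has smooth compactly supported functions $0\leq\rho_j\leq 1$ with $|d\rho_j|\leq 1$, such that on each compact set $\rho_j=1$ for large $j$. We will use the following consequence: if $\Psi$ is integrable outside a compact set, then $\int d\rho_j\wedge\Psi\to 0$.

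\section{Transverse Poincar\'e metrics near an invariant set}

Up to the end of section 7, the foliation $\F$, the set $M$ and the component $\Omega$ are as in Theorem \ref{index}. The purpose of this section is to construct a transverse metric on $X\setminus M$ which satisfies (\ref{model}) near $M$ up to square integrable errors. We begin in one variable.

\begin{lem} \label{compare} \ \\
Let $K\subset\C\PP^1$ be a closed set with at least three points, and let $D\subset\C$ be a bounded domain. Denote by $\eta_K$ and $\eta_D$ the Poincar\'e forms of $\C\PP^1\setminus K$ and $D\setminus K$. Put $v=\log(\eta_D/\eta_K)\geq 0$ and $g=v+|dv|_{\eta_K}$. Then $g$ tends to $0$ at every point of $K\cap D$, and
$$\int_{D'\setminus K}g^2\,\eta_K<\infty\quad\text{for every }D'\Subset D.$$
\end{lem}

{\it Proof.} We have
\begin{equation} \label{veq}
i\pa\opa v=(e^v-1)\,\eta_K .
\end{equation}
Let $t_m\in D\setminus K$ converge to $s\in K\cap D$. Let $f_m:\D\to\C\PP^1\setminus K$ be a universal covering of the component of $t_m$, with $f_m(0)=t_m$. The $f_m$ form a normal family by Montel's theorem. They omit the value $s$, so by Hurwitz's theorem they converge locally uniformly to the constant $s$.\\

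For fixed $r<1$ and large $m$ we therefore have $f_m(r\D)\subset D\setminus K$. The Schwarz lemma bounds $v\circ f_m$ on $r\D$ by the logarithm of the ratio of the Poincar\'e forms of $r\D$ and $\D$. Since $r$ is arbitrary, $v\circ f_m\to 0$ locally uniformly. By (\ref{veq}) the same is true of the Laplacians of $v\circ f_m$, so the interior gradient estimate gives $d(v\circ f_m)(0)\to 0$. Thus $g(t_m)\to 0$.\\

Now choose $\chi\in\mathcal{C}^\infty_c(D)$ equal to $1$ on $D'$, and put $v_\varepsilon=\max(v-\varepsilon,0)$. By what we just proved, $v$ is bounded on $\mathrm{supp}\,\chi\setminus K$, and $\chi^2v_\varepsilon$ has compact support in $D\setminus K$. Multiplying (\ref{veq}) by $\chi^2v_\varepsilon$ and integrating by parts yields
$$2\int\chi^2v_\varepsilon(e^v-1)\,\eta_K+\frac12\int\chi^2|\nabla v_\varepsilon|^2dA\ \leq\ 2\int v^2|\nabla\chi|^2dA\ <\ \infty,$$
where $\nabla$ and $dA$ are Euclidean. We let $\varepsilon\to 0$. The assertion follows because $e^v-1\geq v$ and the Dirichlet integral is conformally invariant.\hfill$\square$\\

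We cover $M$ by finitely many open sets $U_\alpha$ of two kinds, and define a transverse metric $\eta_\alpha$ on each $U_\alpha\setminus M$.
\begin{enumerate}
\item[(a)] $U_\alpha\simeq\D\times\D$ is a foliated chart whose closure misses $\Sing$. Here $M\cap U_\alpha=\D\times K_\alpha$, and $\eta_\alpha$ is the pull-back of the Poincar\'e form of $\D\setminus K_\alpha$.
\item[(b)] $U_\alpha=U_p$ for a singular point $p\in M$, and the closure of $U_p$ contains no other singular point. Here $\eta_\alpha=\eta_p$ is the pull-back by $t_p$ of the Poincar\'e form of $E_p\setminus K_p$, with $K_p$ as in (\ref{local}).
\end{enumerate}
Each $\eta_\alpha$ satisfies (\ref{model}).\\

Near any regular point of $M\cap U_\alpha$ there is a transverse coordinate in which $\eta_\alpha$ is a form $\eta_K$ as in Lemma \ref{compare}, with $K$ locally equal to the trace of $M$. This is clear in case (a). In case (b), off the axes, we lift $K_p$ to the covering $\C\to E_p$. At a point of the axis $y=0$ we use the coordinate $yx^{-\lambda}$ and lift $K_p$ to the covering $\C^\ast\to E_p$. The other axis is symmetric. Our claim holds because coverings preserve Poincar\'e forms.\\

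Let $\chi_\ast\in\mathcal{C}^\infty_c(X\setminus M)$ and $\chi_\alpha\in\mathcal{C}^\infty_c(U_\alpha)$ form a partition of unity on $X$, and let $\eta_\ast$ be any transverse metric on $X$. Writing $\eta_\alpha=e^{\psi_\alpha}i\varpi\wedge\ol\varpi$ and $\eta_\ast=e^{\psi_\ast}i\varpi\wedge\ol\varpi$, we define a transverse metric on $X\setminus M$ by
$$\eta_0=\exp\Big(\chi_\ast\psi_\ast+\sum_\alpha\chi_\alpha\psi_\alpha\Big)\,i\varpi\wedge\ol\varpi .$$
The associated forms are denoted by $\theta_0,\xi_0,\tau_0,\Phi_0$.

\begin{prop} \label{approx} \ \\
\vspace{-0.5cm}
\begin{enumerate}
\item[(i)] Near a singular point $p\in M$ we have $\eta_0=\eta_p$, hence $\xi_0=0$ and $\tau_0=0$.
\item[(ii)] Let $\D\times D$ be a small foliated chart around a regular point $q\in M$, with $M$ given by $\D\times K$. Near $q$, the form $\eta_0$ is bounded above and below by positive multiples of the Poincar\'e form of $D\setminus K$.
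\item[(iii)] The function $|\xi_0|+|\tau_0|+|d\tau_0|$ tends to $0$ at $M$ and is square integrable near $M$. Here norms and volume refer to the Hermitian metric $\omega_o+\eta_0$.
\end{enumerate}
\end{prop}

{\it Proof.} Assertion (i) holds because $\chi_p=1$ near $p$. By compactness, it remains to work near a regular point $q\in M$. Fix $\gamma$ with $q\in U_\gamma$, and consider the indices $\alpha$ with $q\in\mathrm{supp}\,\chi_\alpha$.\\

The functions $v_\alpha=\log(\eta_\alpha/\eta_\gamma)$ depend only on the transverse coordinate $t$. We compare both $\eta_\alpha$ and $\eta_\gamma$ with the Poincar\'e form of $D\setminus K$ by Lemma \ref{compare}. This gives (ii). It also shows that
$$g=\sum_\alpha\big(|v_\alpha|+|dv_\alpha|_{\eta_\gamma}\big)$$
tends to $0$ at $K$, and that $g^2\eta_\gamma$ is locally integrable on the transversal. Near $q$ the metric $\omega_o+\eta_0$ is comparable to $i\,dz\wedge d\ol z+\eta_\gamma$. So $g$ is square integrable near $q$.\\

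We have $\eta_0=\exp(\sum\chi_\alpha v_\alpha)\,\eta_\gamma$ and $i\pa\opa v_\alpha=\eta_\alpha-\eta_\gamma$. Therefore
\begin{align*}
\xi_0=&\ \Big(\sum\chi_\alpha e^{v_\alpha}-e^{\sum\chi_\alpha v_\alpha}\Big)\eta_\gamma\\
&+\sum\big(i\pa\chi_\alpha\wedge\opa v_\alpha+i\pa v_\alpha\wedge\opa\chi_\alpha+v_\alpha\,i\pa\opa\chi_\alpha\big),\\
\tau_0=&\ \sum v_\alpha\,\pa_\F\chi_\alpha .
\end{align*}
Here $\pa_\F\chi_\alpha$ is the smooth form that agrees with $\pa\chi_\alpha$ on $T\F$ and vanishes on its $\omega_o$-orthogonal complement. Forms that are smooth near $q$ have bounded norm for $\omega_o+\eta_0$. Hence $|\xi_0|+|\tau_0|+|d\tau_0|\lesssim g$, which proves (iii).\hfill$\square$

\section{A complete K\"ahler metric on $\Omega$}

In this section we turn $\omega_o+\eta_0$ into a complete K\"ahler metric. The infinite volume of this metric will be needed in section 6.

\begin{prop} \label{kaehler} \ \\
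There is a complete K\"ahler metric $\omega$ on $\Omega$ with the following properties.
\begin{enumerate}
\item[(i)] The function $a=\tr_\omega\,\eta_0$ is bounded. It is bounded below by a positive constant outside any neighborhood of $\Omega\cap\Sing$.
\item[(ii)] The function $|\xi_0|_\omega+|\tau_0|_\omega+|d\tau_0|_\omega$ tends to $0$ at infinity in $\Omega$, and it is square integrable outside a compact subset of $\Omega$.
\item[(iii)] $(\Omega,\omega)$ has infinite volume.
\end{enumerate}
\end{prop}

{\it Proof.} Near a singular point $p\in M$ put $|w|^2=|x|^2+|y|^2$ and $\ell=-\log|w|^2$. For small $|w|$ we have
\begin{equation} \label{cusp}
i\pa\log\ell\wedge\opa\log\ell\ \leq\ i\pa\opa(-\log\ell)\ \lesssim\ |w|^{-2}\omega_o .
\end{equation}
Let $\varphi$ be a smooth function on $X\setminus(M\cap\Sing)$ that equals $-\log\ell$ near each of these points. For large $A$ the form $\omega_1=A\omega_o+i\pa\opa\varphi$ is K\"ahler, and it is complete on $X\setminus(M\cap\Sing)$ by (\ref{cusp}). We set
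$$\omega=\omega_1+\theta_0=\omega_1+\eta_0+\xi_0 .$$
This form is closed. By Proposition \ref{approx} (iii), $\xi_0$ is small compared with $\omega_o+\eta_0$ outside a compact subset of $\Omega$. So for large $A$ we have
$$\tfrac12(\omega_1+\eta_0)\leq\omega\leq 2(\omega_1+\eta_0).$$

A divergent path in $\Omega$ of finite $\omega_1$-length converges to a regular point of $M$. By Proposition \ref{approx} (ii) it has infinite $\eta_0$-length. Hence $\omega$ is complete.\\

Away from $M\cap\Sing$ the metric $\omega$ is comparable to $\omega_o+\eta_0$. So (ii) follows from Proposition \ref{approx} (i) and (iii).\\

As $\eta_0$ has rank at most one, $a$ is comparable to $b/(1+b)$, where $b=\tr_{\omega_1}\eta_0$. To prove (i), we must bound $b$ from below near $M$. Near a regular point this follows from Proposition \ref{approx} (ii). Near a singular point $p\in M$ we have $\eta_p\gtrsim i\,dt_p\wedge d\ol t_p$, by comparison with the Poincar\'e form of a once punctured torus. Moreover $|dt_p|^2_{\omega_o}\gtrsim|w|^{-2}$, because $dt_p=dy/y-\lambda\,dx/x$. Together with (\ref{cusp}) this gives $b\gtrsim 1$.\\

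It remains to prove (iii). Since $X\setminus\Sing$ is connected, $\pa\Omega$ contains a regular point $q$. In a foliated chart as in Proposition \ref{approx} (ii), the domain $\Omega$ corresponds to a union $V$ of components of $D\setminus K$, and $q$ corresponds to a point $s\in K\cap\pa V$. It suffices to show that $V$ has infinite Poincar\'e area in every neighborhood of $s$.\\

Take $t\in V$ close to $s$. Let $s_1\in K$ be nearest to $t$, and put $\delta=|t-s_1|$. Let $r$ be the largest distance from $s_1$ to a point $s_2\in K$ with $|s_2-s_1|\leq\delta$. We have $r>0$, because $K$ has no isolated point. If $r\geq\delta/2$, the disc of radius $r/2$ around $t$ lies in $V$. If $r<\delta/2$, the annulus $\lbrace r<|\zeta-s_1|\leq\delta\rbrace$ misses $K$ and contains $t$, so it lies in $V$. In both cases $V$ contains a disc of radius $r/2$ inside $\lbrace|\zeta-s_1|\leq 3r\rbrace$.\\

By comparison with $\C\setminus\lbrace s_1,s_2\rbrace$ and scaling, the Poincar\'e area of this disc is at least an absolute positive constant. As $t\to s$, these discs shrink to the point $s\notin V$. So the area cannot be finite near $s$.\hfill$\square$\\

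From now on, norms and $L^2$-spaces refer to $\omega$, and $dV=\omega^2/2$.

\section{An integral formula for the Baum--Bott indices}

We can now express the sum of the indices as a real integral.

\begin{prop} \label{formula} \ \\
The form $\mathcal{Q}(\eta_0)$ is integrable on $\Omega$, and
$$4\pi^2\sum_{p\in\Omega\cap\Sing}\BB(p)=\int_\Omega\mathcal{Q}(\eta_0).$$
\end{prop}

{\it Proof.} Outside a compact subset of $\Omega$ we have
$$|\mathcal{Q}(\eta_0)|\lesssim|\xi_0|^2+|\tau_0|^2,\qquad|\Phi_0|\lesssim|\tau_0|\,(|d\tau_0|+|\xi_0|).$$
By Proposition \ref{kaehler} (ii), both forms are integrable there. Remove small balls around the singular points in $\Omega$, apply Stokes' theorem to $\rho_j\Phi_0$, and let the radii tend to $0$. For large $j$, Lemma \ref{identities} gives
$$\int_\Omega\rho_j\,\mathcal{Q}(\eta_0)+\int_\Omega d\rho_j\wedge\Phi_0=4\pi^2\sum_{p\in\Omega\cap\Sing}\BB(p).$$
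We conclude by letting $j\to\infty$.\hfill$\square$\\

The integral is unchanged by a large class of modifications of $\eta_0$. We write $\Delta u=\tr_\omega\,i\pa\opa u$. For a real $(1,1)$-form $\gamma$ we have the pointwise identity
\begin{equation} \label{hodge}
\gamma\wedge\gamma=\big((\tr_\omega\gamma)^2-|\gamma|^2\big)\,dV,
\end{equation}
where $|\gamma|^2$ is the sum of the squares of the eigenvalues of $\gamma$.

\begin{prop} \label{invariance} \ \\
Let $u$ be a smooth bounded real function on $\Omega$ such that $u$, $du$ and $\Delta u$ are square integrable. Then $\mathcal{Q}(e^u\eta_0)$ is integrable, and
$$\int_\Omega\mathcal{Q}(e^u\eta_0)=\int_\Omega\mathcal{Q}(\eta_0).$$
\end{prop}

{\it Proof.} Put $\gamma=i\pa\opa u=-i\,d(\pa u)$. By (\ref{hodge}) and Stokes' theorem,
$$\Vert\rho_j\gamma\Vert^2=\Vert\rho_j\Delta u\Vert^2-\int_\Omega\rho_j^2\,\gamma\wedge\gamma\ \leq\ \Vert\Delta u\Vert^2+C\,\Vert du\Vert\,\Vert\rho_j\gamma\Vert$$
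with $C$ independent of $j$. Hence $\gamma\in L^2$.\\

For $\eta=e^u\eta_0$ we have
\begin{equation} \label{newxi}
\xi=\xi_0+\gamma-(e^u-1)\eta_0,\qquad e(\eta)=i(\tau_0+\pa u)\wedge\ol{(\tau_0+\pa u)}\wedge\eta,
\end{equation}
the second formula being valid off $\Sing$. The form $\eta_0$ is bounded and $|e^u-1|\lesssim|u|$. So $\xi\in L^2$ and $e(\eta)\in L^1$, and $\mathcal{Q}(\eta)$ is integrable.\\

The first identity of Lemma \ref{identities} gives $\mathcal{Q}(\eta)-\mathcal{Q}(\eta_0)=d\Psi$ on $\Omega$, where
\begin{align*}
\Psi&=-i\,\pa u\wedge(2\theta_0+\gamma)+2i\,(\pa\eta-\pa\eta_0)\\
&=-i\,\pa u\wedge\big(2\xi_0+\gamma-2(e^u-1)\eta_0\big)+2i\,(e^u-1)\,\pa\eta_0 .
\end{align*}
The form $\pa\eta_0$ is smooth on $\Omega$ and equals $\tau_0\wedge\eta_0$ off $\Sing$, so it lies in $L^2$. Thus each term of $\Psi$ is a product of two $L^2$-forms. Therefore $\Psi$ is integrable, and $\int_\Omega d\Psi=0$ by completeness.\hfill$\square$

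\section{A Liouville type equation}

By (\ref{hodge}), the form $\mathcal{Q}(\eta)$ is nonpositive as soon as $\tr_\omega\xi=0$. Put $h=\tr_\omega\xi_0$. In view of (\ref{newxi}), we have to solve
\begin{equation} \label{liouville}
\Delta u+h=a\,(e^u-1).
\end{equation}
By Proposition \ref{kaehler} we have $h\in L^2$, and there are a compact set $\Lambda\subset\Omega$ and a constant $c>0$ such that
$$a\geq c,\qquad|h|\leq a/4\qquad\text{on }\Omega\setminus\Lambda .$$
We fix an exhaustion of $\Omega$ by smoothly bounded domains $G_j\Subset\Omega$.

\begin{lem} \label{barrier} \ \\
There is a smooth bounded function $f\geq 0$ on $\Omega$ with $\Delta f+|h|\leq a/2$.
\end{lem}

{\it Proof.} Choose $\kappa\in\mathcal{C}^\infty_c(\Omega)$ with $\kappa\geq 0$, and with $\kappa\geq|h|+1$ on $\Lambda$. For $0<\varepsilon<1$ and large $j$, solve
$$\varepsilon\phi-\Delta\phi=\varepsilon\kappa\ \text{ on }G_j,\qquad\phi=0\ \text{ on }\pa G_j .$$
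By the maximum principle, the solutions increase with $j$, satisfy $0\leq\phi\leq\max\kappa$, and attain their maximum on $\mathrm{supp}\,\kappa$. Integration by parts gives $\Vert\phi\Vert\leq\Vert\kappa\Vert$ and $\Vert\pa\phi\Vert^2\leq\varepsilon\Vert\kappa\Vert^2$. Their limit $\phi_\varepsilon$ is a smooth solution on $\Omega$ with the same properties.\\

The functions $\phi_\varepsilon$ and $\Delta\phi_\varepsilon$ are uniformly bounded. So, along a sequence $\varepsilon\to 0$, the $\phi_\varepsilon$ converge locally uniformly. The limit has zero gradient and is square integrable. Since $\Omega$ is connected and has infinite volume, the limit is $0$. Hence $\sup_\Omega\phi_\varepsilon=\max_{\mathrm{supp}\,\kappa}\phi_\varepsilon$ tends to $0$ along this sequence.\\

Fix $\varepsilon$ with $\phi_\varepsilon\leq\min(1,c/4)$, and put $f=\phi_\varepsilon/\varepsilon$. Then $\Delta f=\phi_\varepsilon-\kappa$. It follows that $\Delta f+|h|\leq 0$ on $\Lambda$, and $\Delta f+|h|\leq c/4+a/4\leq a/2$ on $\Omega\setminus\Lambda$.\hfill$\square$

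\begin{prop} \label{solution} \ \\
Equation (\ref{liouville}) has a smooth bounded solution $u$ on $\Omega$ such that $u$, $du$ and $\Delta u$ are square integrable.
\end{prop}

{\it Proof.} Let $f$ be as in Lemma \ref{barrier}. Since $e-1>\frac12$ and $1-e^{-1}>\frac12$, we have
\begin{align*}
\Delta(f+1)+h&\leq a/2\leq a\,(e^{f+1}-1),\\
\Delta(-f-1)+h&\geq-a/2\geq a\,(e^{-f-1}-1).
\end{align*}
The method of sub- and supersolutions therefore gives a solution $u_j$ of (\ref{liouville}) on $G_j$ with $u_j=0$ on $\pa G_j$ and $|u_j|\leq f+1$. In particular the $u_j$ are uniformly bounded, and so $u_j(e^{u_j}-1)\geq c_1u_j^2$ with $c_1>0$ independent of $j$.\\

Multiplying the equation by $u_j$ and integrating by parts, we obtain
$$\Vert\pa u_j\Vert^2+c_1\int_{G_j}a\,u_j^2\,dV\leq\Vert h\Vert\,\Vert u_j\Vert .$$
On the other hand,
$$\Vert u_j\Vert^2\leq c^{-1}\int_{G_j}a\,u_j^2\,dV+\sup(f+1)^2\,\mathrm{Vol}(\Lambda).$$
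Thus $\Vert u_j\Vert$ and $\Vert du_j\Vert$ are bounded. By interior elliptic estimates, a subsequence converges to a smooth bounded solution $u$ on $\Omega$ with $u,du\in L^2$. As $a$ is bounded, (\ref{liouville}) shows that $\Delta u\in L^2$.\hfill$\square$

\section{Proof of Theorem \ref{index}}

Let $u$ be given by Proposition \ref{solution}, and put $\eta=e^u\eta_0$. Then $\tr_\omega\xi=0$. Propositions \ref{formula} and \ref{invariance} together with (\ref{hodge}) give
\begin{equation} \label{final}
4\pi^2\sum_{p\in\Omega\cap\Sing}\BB(p)=-\int_\Omega|\xi|^2\,dV-2\int_\Omega e(\eta).
\end{equation}
So the sum is real and nonpositive.\\

Suppose that the sum vanishes. Then $\xi=0$ and $\sigma=0$ on $\Omega$. The second equation says that $d\varpi=-\pa\psi\wedge\varpi$ with $\psi$ smooth, so $d\varpi$ vanishes at each singular point in $\Omega$. At a hyperbolic point we have $d\varpi=(1+\lambda)\,dx\wedge dy\neq 0$. Hence $\Omega$ contains no hyperbolic singular point.\\

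Finally, suppose that $\Omega$ contains no singular point. Then the sum is empty, and again $\xi=0$ and $\sigma=0$. In a foliated chart with $\varpi=dt$, this means that $\psi$ depends only on $t$ and satisfies $\psi_{t\ol t}=e^\psi$. So $\eta$ is locally the pull-back of the Poincar\'e form of $\D$ by a holomorphic submersion, which is unique up to $\mathrm{Aut}(\D)$. Analytic continuation gives an equivariant holomorphic submersion $F:\tilde\Omega\to\D$ that is constant on the leaves and pulls back the Poincar\'e form to the lift of $\eta$.\\

By Proposition \ref{kaehler} (i) and the boundedness of $u$, we have $\tr_\omega\eta\geq c_2>0$ on $\Omega$. Hence $\eta\geq c_2\,\omega$ on the $\omega$-orthogonal complement of $T\F$. Use this complement to lift paths from $\D$ to $\tilde\Omega$. A path of finite hyperbolic length has lifts of bounded $\omega$-length, and these exist for all time because $\omega$ is complete. Lifting the radii of $\D$ therefore trivializes $F$ as a smooth fibration. Its fibers are connected, since $\tilde\Omega$ is, so they are the leaves of the lifted foliation.\hfill$\square$

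\section{Proof of Theorem \ref{main}}

We first use Theorem \ref{index} to identify the minimal set, and then read off the leaf closures.\\

{\it Proof of Theorem \ref{main}.} By the local picture in section 2, every leaf meets the compact complement of a union of small open bidiscs around the singular points. By Zorn's lemma, the closure of any leaf therefore contains a set $M^\circ$ that is minimal among the nonempty closed invariant subsets of $\C\PP^2\setminus\Sing$. Let $M$ be the closure of $M^\circ$ in $\C\PP^2$.\\

The points of $M^\circ$ that are not isolated in their transversal form a closed invariant subset of $M^\circ$. If this subset were empty, $M^\circ$ would be an analytic curve in $\C\PP^2\setminus\Sing$. By the theorems of Remmert--Stein and Chow, $M$ would then be an invariant algebraic curve. So the subset is all of $M^\circ$, and $M$ is transversely perfect.\\

If a component $\Omega$ of $\C\PP^2\setminus M$ contained a singular point, Theorem \ref{index} would contradict (\ref{star}) for $I=\Omega\cap\Sing$. Hence $M$ contains $\Sing$, which is nonempty. By (\ref{local}), $M$ contains every separatrix. By minimality, it is the closure of each of them. So $M$ does not depend on the leaf we started from, and (i) holds with $J=M$.\\

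If $J\neq\C\PP^2$, then $\pa J\setminus\Sing$ is a nonempty closed invariant subset of $M^\circ$. Therefore $\pa J=J$, that is, $J$ is nowhere dense. The components of the complement contain no singular point, so Theorem \ref{index} applies to them. On such a component the holonomy preserves a transverse metric, so no holonomy germ there is contracting. This proves (ii).\\

A leaf in $J$ is dense in $J$ by minimality. Let $L$ be a leaf in a component $\Omega$, and let $\Gamma\subset\mathrm{Aut}(\D)$ be the image of $\pi_1(\Omega)$. By (i) we have $\ol L=J\cup Y$ with $Y=\ol L\cap\Omega$. The preimage of $L$ in $\tilde\Omega$ is $F^{-1}(\Gamma\zeta)$ for some $\zeta\in\D$. Since $F$ is open and $\mathrm{Aut}(\D)$ acts properly, the preimage of $Y$ is $F^{-1}(\ol\Gamma\zeta)$. The orbit $\ol\Gamma\zeta$ of the Lie group $\ol\Gamma$ is a closed real-analytic submanifold of $\D$ of dimension $0$, $1$ or $2$. These three cases give the three possibilities in (iii).\hfill$\square$\\

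{\it Proof of Corollary \ref{generic}.} The foliations of degree $d$ with nondegenerate singularities form a Zariski open set. Each of them has $d^2+d+1$ singular points, whose indices are locally holomorphic functions of the foliation and have sum $(d+2)^2$. By the theorem of Lins Neto and Pereira \cite{LP}, for $d\geq 2$ the map sending a foliation to its indices has generic rank $d^2+d$. So the sum over a nonempty proper subset of the singular points is nowhere locally constant.\\

It follows that the foliations for which one of these partial sums is real form, locally, a proper real-analytic subset. Outside this subset (\ref{star}) holds. Moreover all singular points are then hyperbolic, since a real $\lambda$ gives a real index.\\

When the singular points are hyperbolic, an invariant algebraic curve has only nodes as singularities, so its degree is at most $d+2$ by \cite{CL}. Having an invariant curve of degree at most $d+2$ is a closed algebraic condition, and the Jouanolou foliation does not satisfy it \cite{J}. This proves the first assertion.\\

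The singular points of the Jouanolou foliation all have the nonreal eigenvalue ratio $(d+2+i\sqrt3\,d)/(d+2-i\sqrt3\,d)$, so their common index is $(d+2)^2/(d^2+d+1)>0$. For nearby foliations the singular points remain hyperbolic and the indices have positive real part. By the preceding paragraph there is still no invariant algebraic curve, so Theorem \ref{main} applies.\hfill$\square$

\end{document}
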